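\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand\dR{\mathbb R}
\newcommand\dC{\mathbb C}
\newcommand\dT{\mathbb T}
\newcommand\dZ{\mathbb Z}
\newcommand\cC{\mathcal C}
\newcommand\cD{\mathcal D}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cH{\mathcal H}
\newcommand\cN{\mathcal N}
\newcommand\cS{\mathcal S}
\newcommand\fm{\mathfrak m}
\newcommand\eps{\varepsilon}
\newcommand\rmd{\,\mathrm d}
\DeclareMathOperator\capa{cap}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\supp{supp}
\DeclareMathOperator\dv{div}
\DeclareMathOperator\Real{Re}
\DeclareMathOperator\Imag{Im}

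\title[Kolmogorov's problem for Schr\"odinger equations]{Kolmogorov's problem on widths for Schr\"odinger equations and the conformal capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Kolmogorov widths of the solutions of $(-\Delta+V)u=0$ in a bounded open set in $\dR^n$, restricted to a relatively compact subset. For every bounded potential we prove a sharp asymptotic bound for the entropy in terms of the conformal capacity of the two sets. For almost every potential this bound is attained, which gives a Weyl law for the logarithms of the widths. In contrast, for $n\ge3$ there are pairs of convex sets for which a smooth potential that is generic in the sense of Baire obeys no asymptotic law of this type. The proofs combine Krein-type formulae, trace asymptotics for pseudodifferential operators and a scaling lemma for matrices.
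\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the solutions of the equation
\[
 (-\Delta+V)u=0
\]
in a bounded open set $\Omega\subset\dR^n$, $n\ge2$, and with the amount of information that they carry into a smaller open set $\Omega_0\Subset\Omega$. Both sets have smooth boundaries, and $V$ is real and bounded. Let $\cH_V(\Omega)\subset L_2(\Omega)$ be the space of square integrable solutions. The restriction operator
\[
 R_V\colon\cH_V(\Omega)\to L_2(\Omega_0),\qquad R_Vu=u|_{\Omega_0},
\]
is compact. Its singular values $s_k(R_V)$ are the Kolmogorov widths of the image of the unit ball. We also use the function
\[
 \cS_V(L):=\sum_k\log_+\bigl(e^Ls_k(R_V)\bigr).
\]
For real-valued solutions, the $\eps$-entropy of the image of the unit ball lies between $\cS_V(\log\frac1\eps)$ and $\cS_V(\log\frac C\eps)$; cf.\ Mityagin \cite{Mi61}. Kolmogorov's problem, posed originally for the Cauchy--Riemann equations, is to decide whether the entropy and the logarithms of the widths have exact power asymptotics, and to find the coefficient.

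Our aim is to answer this question for Schr\"odinger equations. The answer involves the conformal capacity
\[
 \capa(\Omega_0,\Omega):=\inf\Bigl\{\int|\nabla\psi|^n\rmd x\colon \psi\in C_0^\infty(\Omega;\dR),\ \psi=1\text{ on }\Omega_0\Bigr\}
\]
through the constant
\begin{equation}\label{defC}
 \cC:=c_n\capa(\Omega_0,\Omega),\qquad c_n:=(2\pi)^{1-n}\omega_{n-1},
\end{equation}
where $\omega_{n-1}$ is the volume of the unit ball in $\dR^{n-1}$. In Theorem~\ref{th:upper} we show that \emph{every} $V$ satisfies
\begin{equation}\label{intro1}
 \limsup_{L\to\infty}L^{-n}\cS_V(L)\le \cC/n.
\end{equation}
Our main result, Theorem~\ref{th:main}, states that \emph{almost every} $V$ satisfies
\begin{equation}\label{intro2}
 \cS_V(L)\sim\frac{\cC}{n}L^n,\qquad
 \log s_k(R_V)\sim-\Bigl(\frac k\cC\Bigr)^{\frac1{n-1}},\qquad L,k\to\infty.
\end{equation}
More precisely, \eqref{intro2} holds for $V=t(V_0+W)$, where $V_0$ is arbitrary, $W$ is almost any sample of a Gaussian Fourier series, and $t$ is almost any real number. The series may be $C^\infty$-smooth and arbitrarily small. Exceptional potentials cannot be avoided when $n\ge3$. By Theorem~\ref{th:baire}, for a thin ellipsoid in a ball the law \eqref{intro2} fails for $V=0$, and $k^{-1/(n-1)}\log s_k(R_V)$ has no limit for a dense $G_\delta$ set of smooth potentials. Thus for smooth potentials the answer to Kolmogorov's question is negative in general and positive almost surely.

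The proof loosely resembles that of Behrndt, Grubb, Langer and Lotoreichik \cite{BGLL}, whose factorization for $\delta$-interactions we adapt in Corollary~\ref{co:dtn}. They factorize a resolvent difference by a Krein-type formula and interchange the factors, so that the singular values are governed by a pseudodifferential operator ($\psi$do) on a closed manifold. Here $R_V$ factorizes through an off-diagonal block of a resolvent, and this block has no symbol. We therefore conjugate by a weight $e^{L\psi}$, which gives a semiclassical operator $P$. Interchanging the factors in $P^*P$ expresses the derivative of the entropy of $P^{-1}$, with respect to the weight, as the trace of a $\psi$do. Its leading term is the $n$-Laplacian of $\psi$, and this proves \eqref{intro1}. For the converse we use the Krein-type formula for many interactions of rank one. It shows that a tiny potential can realize the bound given by the best weight.

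For holomorphic functions of one variable Kolmogorov's problem was solved by Erokhin, Babenko, Levin and Tikhomirov, and Widom \cite{W72}. In several variables it was solved by Zakharyuta and Nivoche \cite{N04}; see also Bandtlow and Nivoche \cite{BN22} and the survey \cite{Z11}. For second-order equations in dimension $n\ge3$ we know of no earlier formula for the coefficient outside special geometries, and of no example in which the limit fails to exist. Spaces of harmonic functions were studied by Zakharyuta \cite{Z94}, and a radial case was treated by Bruneau and Raikov \cite{BR18}. Bounds of the form $s_k\le C\exp(-ck^\beta)$ are basic in the instability theory of inverse problems, see Mandache \cite{M01} and Koch, R\"uland and Salo \cite{KRS21}. They are equally basic in multiscale numerical methods, see Bebendorf and Hackbusch \cite{BH03}, Babu\v ska and Lipton \cite{BL11} and Ma \cite{Ma}. The exponent $\beta=1/(n-1)$ is classical for analytic coefficients. It also corresponds to the dimension bounds of Colding and Minicozzi \cite{CM98} and Li and Wang \cite{LW00}. What is new in \eqref{intro1} and \eqref{intro2} is the coefficient and the matching lower bound.

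Several other ideas used below have precedents. Melin and Sj\"ostrand \cite{MS02} estimated determinants by optimizing over exponential weights. Sj\"ostrand \cite{S09} showed that small random potentials restore Weyl laws for non-self-adjoint operators. A related optimization over weights was proposed for lattice models by Wang, Song and Wang \cite{WSW24}. The passage from one good potential to almost all by subharmonicity follows the work on resonances of Christiansen \cite{C05} and Dinh and Vu \cite{DV14}; see also Cunningham \cite{Cu26}. Lemma~\ref{le:matrix} is an approximate form of the duality for valuated matroid intersection in Murota \cite{Mu96}. Its proof adapts the shortest cycle argument of Brown et al.\ \cite{BLPST}.

\section{The operators}\label{sec:op}

The capacity is invariant under dilations, so we may assume that $\overline\Omega\subset(-\pi,\pi)^n$. We regard this cube as a subset of the torus $\dT:=\dR^n/2\pi\dZ^n$. A \emph{condenser} is a pair of non-empty open sets $\Omega_0\Subset\Omega\Subset(-\pi,\pi)^n$ with smooth boundaries. Its capacity is positive by Poincar\'e's inequality. Shrinking $\Omega_0$ or enlarging $\Omega$ increases neither the capacity nor the numbers $s_k(R_V)$.

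Let $\Theta_s$ be the flow of a smooth vector field that points strictly inwards on $\partial\Omega_0$ and strictly outwards on $\partial\Omega$. For small $s>0$ we have $\Theta_s\Omega_0\Subset\Omega_0$ and $\Omega\Subset\Theta_s\Omega$. Since $\Theta_s$ tends to the identity in $C^1$,
\begin{equation}\label{stable}
 \capa(\Theta_s\Omega_0,\Theta_s\Omega)\to\capa(\Omega_0,\Omega),\qquad s\to0.
\end{equation}
For real $\psi\in C^\infty(\dT)$ we set
\[
 \cE(\psi):=\frac{c_n}{n}\int_\dT|\nabla\psi|^n\rmd x.
\]

For a bounded operator $T$ between Hilbert spaces let
\[
 \cF(T):=\log\sup_{k\ge0}\|\wedge^kT\|\in[0,\infty].
\]
Then $\cF(ST)\le\cF(S)+\cF(T)$, and $\cF$ vanishes on contractions. For compact $T$ we have $\cF(T)=\sum_k\log_+s_k(T)$, so that $\cS_V(L)=\cF(e^LR_V)$. On compact operators $\cF$ is norm continuous, and it is subharmonic along holomorphic families. For a real function $\phi$ we write $T^\phi:=e^\phi Te^{-\phi}$.

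For complex $q\in L_\infty(\dT)$ let $A_q:=-\Delta+q$ with domain $H^2(\dT)$. If $A_q$ is invertible, we put $G_q:=A_q^{-1}$ and
\[
 \Phi_L(q):=\cF\bigl(e^L1_{\Omega_0}G_q1_{\dT\setminus\Omega}\bigr).
\]

\begin{lem}\label{le:factor}
Suppose that $A_q$ is invertible and $q=V$ on $\Omega$. Let $\psi\in C_0^\infty(\Omega;\dR)$ equal $1$ on $\Omega_0$. Then there is a constant $c$ such that, for all $L$,
\[
 \cS_V(L-c)\le\cF(G_q^{L\psi}),\qquad
 \Phi_L(q)\le\cF(G_q^{L\psi}),\qquad
 \Phi_L(q)\le\cS_V(L+c).
\]
\end{lem}

\begin{proof}
Choose $\zeta\in C_0^\infty(\Omega)$ equal to $1$ near $\supp\psi$. By interior regularity, $Ku:=[-\Delta,\zeta]u$ is bounded from $\cH_V(\Omega)$ to $L_2(\dT)$. Moreover, $\zeta u=G_qKu$, and $\psi=0$ on $\supp Ku$. Hence $e^LR_V=1_{\Omega_0}G_q^{L\psi}K$, which gives the first inequality. The second follows from
$e^L1_{\Omega_0}G_q1_{\dT\setminus\Omega}=1_{\Omega_0}G_q^{L\psi}1_{\dT\setminus\Omega}$.
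The third holds because $1_\Omega G_q1_{\dT\setminus\Omega}$ is a bounded operator into $\cH_V(\Omega)$.
\end{proof}

The poles of $G_q$ will be removed by the following determinant.

\begin{lem}\label{le:det}
For $L\ge1$ there is a holomorphic function $d_L(q)$, defined for $\|q\|_\infty\le L^{1/2}$, which is non-zero exactly when $A_q$ is invertible. In that case
\begin{gather}
 -CL^{n/4}\log\bigl(1+3L\|G_q\|\bigr)\le\log|d_L(q)|\le CL^{n/4},\label{det1}\\
 \log|d_L(q)|+\cF(\lambda G_q)\le C\lambda^{n/2}+CL^{n/4},\qquad\lambda>0,\label{det2}
\end{gather}
where $C$ depends only on $n$.
\end{lem}

\begin{proof}
Let $r=L^{1/2}$ and let $\Pi$ be the spectral projection of $-\Delta$ for $[0,3r]$. Its rank is $O(L^{n/4})$. The operator $A':=A_q+3r\Pi$ has an inverse of norm at most $1/(2r)$. Put
\[
 T:=A_qA'^{-1}=I-3r\Pi A'^{-1},\qquad d_L(q):=\det T.
\]
Then $T$ is the orthogonal sum of an identity and a matrix of size $O(L^{n/4})$. If $T$ is invertible, then $\log|d_L(q)|=\cF(T)-\cF(T^{-1})$. Now \eqref{det1} follows from $\|T\|\le5/2$ and $T^{-1}=I+3r\Pi G_q$.

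Let $A_1$ and $G_1$ correspond to $q=1$. We have $G_q=G_1(A_1A'^{-1})T^{-1}$ and $\|A_1A'^{-1}\|\le4$. So the left-hand side of \eqref{det2} is at most $\cF(4\lambda G_1)+\cF(T)$. Finally,
$\cF(4\lambda G_1)=\sum_{j\in\dZ^n}\log_+\frac{4\lambda}{1+|j|^2}\le C\lambda^{n/2}$.
\end{proof}

\section{Pseudodifferential trace asymptotics}\label{sec:psido}

In this section we compute $\cF(G_q^{L\psi})$ to leading order. We write $h=1/L$ and $D=-i\nabla$. The following theorem is a standard consequence of the semiclassical functional calculus of Helffer and Robert; see \cite[Chapters 8 and 9]{DS99} and \cite[Chapter 14]{Z12}.

\begin{thm}\label{th:calculus}
Let $Q$ be a self-adjoint semiclassical differential operator on $\dT$ with Weyl symbol $a_0+ha_1+h^2a_2$. Suppose that $a_0-|\xi|^4$, $a_1$ and $a_2$ are real polynomials in $\xi$ of degree at most $3$, with coefficients in a bounded subset of $C^\infty(\dT)$. Then, for $f\in C_0^\infty(\dR)$ and $\psi$ in a bounded subset of $C^\infty(\dT)$,
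\[
 \tr\bigl(\psi f(Q)\bigr)=\frac1{(2\pi h)^n}\Bigl(\iint\psi\bigl(f(a_0)+ha_1f'(a_0)\bigr)\rmd x\rmd\xi+O(h^2)\Bigr)
\]
with a uniform remainder.
\end{thm}

Let $\psi$ vary in a bounded set of real functions in $C^\infty(\dT)$, and let $\|q\|_\infty\le L^{1/2}$. For $0\le t\le1$ we put $\eta:=t\nabla\psi$ and
\[
 P_t:=h^2A_q^{tL\psi}=(hD+i\eta)^2+h^2q,\qquad
 p_t:=|\xi|^2-|\eta|^2+2i\,\xi\cdot\eta.
\]
For $q=0$ the Weyl symbol of $P_t$ is $p_t$. Let $\cN_t(\eps)$ be the number of eigenvalues of $(P_t^*P_t)^{1/2}$ in $[0,\eps]$.

\begin{lem}\label{le:count}
The following estimates hold uniformly.
\begin{enumerate}
\item[(i)] For bounded $\eps>0$ the set $Y=\{\xi\colon|p_t(x,\xi)|\le\eps\}$ satisfies $|Y|\le C\eps$ and $\int_Y(|\xi|^2+|\eta|^2)\rmd\xi\le C\eps^2$.
\item[(ii)] $\cN_t(\eps)\le C\eps h^{-n}$ for $h^{1/2}\le\eps\le1$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) If $|\eta|^2\le4\eps$, then $|\xi|^2\le5\eps$ on $Y$, and both claims follow from $n\ge2$. Otherwise, the component of $\xi\in Y$ along $\eta$ has length at most $\eps/(2|\eta|)$. When this component is fixed, the squared length of the orthogonal component lies in a subinterval of $[\frac12|\eta|^2,2|\eta|^2]$ of length $2\eps$. Thus $|Y|\le C\eps^2|\eta|^{n-4}$, which again gives both claims.

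(ii) We have
\begin{equation}\label{energy}
 \Real(P_tu,u)=\|hDu\|^2-\|\eta u\|^2+h^2\Real(qu,u).
\end{equation}
Let $\|u\|=1$ and $\|P_tu\|\le\eps$. Then $\|hDu\|\le C$. Take a partition of unity $\sum_a\zeta_a^2=1$, subordinate to balls of radius $h^{1/2}$ with centres $x_a$ and bounded overlap, such that $\partial^\alpha\zeta_a=O(h^{-|\alpha|/2})$. Regard $\zeta_au$ as a function on $\dR^n$ and put $p^a:=p_t(x_a,\cdot)$. The function $p^a(hD)\zeta_au-\zeta_aP_tu$ is supported in the $a$th ball and bounded by $Ch^{1/2}(|u|+|hDu|)$. Hence
\[
 \sum_a\|p^a(hD)\zeta_au\|^2\le C\eps^2.
\]
Let $\chi_a$ be the characteristic function of $\{|p^a|\le C'\eps\}$. If $C'$ is large, it follows that $\sum_a\|\chi_a(hD)\zeta_au\|^2\ge\frac12$. We sum this over $\cN_t(\eps)$ orthonormal eigenfunctions and use (i):
\[
 \tfrac12\cN_t(\eps)\le\sum_a\|\chi_a(hD)\zeta_a\|_{\rm HS}^2\le C\eps h^{-n}.\qedhere
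\]
\end{proof}

Fix $\chi\in C_0^\infty((-4,4))$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. Put $\chi_\eps(\lambda):=\chi(\lambda/\eps^2)$. With the Poisson bracket $\{a,b\}=\partial_\xi a\cdot\partial_xb-\partial_xa\cdot\partial_\xi b$ we define
\[
 \cE_\eps(\psi):=\frac1{(2\pi)^n}\int_0^1\iint\psi\,\chi_\eps'(|p_t|^2)\,\frac1i\{\overline{p_t},p_t\}\rmd x\rmd\xi\rmd t.
\]

\begin{lem}\label{le:symbol}
$\cE_\eps(\psi)\to\cE(\psi)$ as $\eps\to0$.
\end{lem}

\begin{proof}
Let $H$ be the Hessian of $t\psi$. Then
\[
 \tfrac1i\{\overline{p_t},p_t\}=2\{\Real p_t,\Imag p_t\}=8(H\xi\cdot\xi+H\eta\cdot\eta).
\]
By Lemma~\ref{le:count}\,(i) the integral over $\xi$ is bounded uniformly in $x$, $t$ and $\eps$. It therefore suffices to find its pointwise limit.

Let $\eta\ne0$. The functions $-\chi_\eps'(|z|^2)$ on $\dC$ form an approximate identity of mass $\pi$. The zero set of $p_t(x,\cdot)$ is the sphere $\{\xi\perp\eta,\ |\xi|=|\eta|\}$, of measure $(n-1)\omega_{n-1}|\eta|^{n-2}$. On this sphere the Jacobian of $p_t(x,\cdot)$ is $4|\eta|^2$, and the mean value of $H\xi\cdot\xi$ is $(|\eta|^2\tr H-H\eta\cdot\eta)/(n-1)$. By the coarea formula,
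$\int\chi_\eps'(|p_t|^2)\frac1i\{\overline{p_t},p_t\}\rmd\xi$ tends to
\[
 -2\pi\omega_{n-1}|\eta|^{n-4}\bigl(|\eta|^2\tr H+(n-2)H\eta\cdot\eta\bigr)
 =-2\pi\omega_{n-1}\dv\bigl(|\eta|^{n-2}\eta\bigr).
\]
At almost every point where $\eta=0$ we also have $H=0$, and there both the integral and the divergence vanish. Integration by parts now shows that $\cE_\eps(\psi)$ tends to $c_n\int_0^1t^{n-1}\rmd t\int|\nabla\psi|^n\rmd x$.
\end{proof}

\begin{prop}\label{pr:szego}
Let $L\to\infty$ along a sequence, and let $\psi_L\to\psi$ in $C^\infty(\dT;\dR)$. Then the following statements hold.
\begin{enumerate}
\item[(i)] Uniformly for all $q$ such that $\|q\|_\infty\le L^{1/2}$ and $A_q$ is invertible,
\[
 \log|d_L(q)|+\cF\bigl(G_q^{L\psi_L}\bigr)\le\bigl(\cE(\psi)+o(1)\bigr)L^n.
\]
\item[(ii)] $\cF\bigl(e^{-L^{1/3}}G_1^{L\psi_L}\bigr)\ge\bigl(\cE(\psi)-o(1)\bigr)L^n$.
\end{enumerate}
\end{prop}

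\begin{proof}
Fix $\eps\in(0,\frac12)$ and define $P_t$ by means of $\psi_L$. The operators
\[
 \mathbf P_t:=\begin{pmatrix}0&P_t^*\\P_t&0\end{pmatrix}
\]
form an analytic family of invertible self-adjoint operators with a fixed domain and compact resolvents. Their positive eigenvalues $\mu_j(t)$ and the corresponding eigenvectors can be chosen analytic in $t$; see \cite[Chapter VII]{K66}. Thus $P_tu_j=\mu_jv_j$ and $P_t^*v_j=\mu_ju_j$, with orthonormal bases $(u_j)$ and $(v_j)$. From $\partial_tP_t=L[\psi_L,P_t]$ we obtain
\[
 \partial_t\log\mu_j=L(\psi_Lv_j,v_j)-L(\psi_Lu_j,u_j).
\]
Put $F(t):=\sum_j\int_{\mu_j(t)}^\infty\chi_\eps(s^2)s^{-1}\rmd s$. Then
\begin{gather}
 \cF(\eps P_t^{-1})\le F(t)\le\cF(2\eps P_t^{-1}),\label{sandwich}\\
 F'(t)=L\tr\Bigl(\psi_L\bigl(\chi_\eps(P_t^*P_t)-\chi_\eps(P_tP_t^*)\bigr)\Bigr).\label{derivative}
\end{gather}
Note that \eqref{derivative} does not involve the logarithms of the small $\mu_j$.

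Replacing $q$ by $0$ changes $\mathbf P_t$ by an operator of norm at most $h^{3/2}$. Hence $\chi_\eps(\mathbf P_t^2)$ changes by an operator of norm $O(h^{3/2})$, whose rank is $O(h^{-n})$ by Lemma~\ref{le:count}\,(ii). The resulting error in \eqref{derivative} is $O(L^{n-1/2})$. For $q=0$ the Weyl symbols of $P_t^*P_t$ and $P_tP_t^*$ are $|p_t|^2\pm\frac h{2i}\{\overline{p_t},p_t\}+O(h^2)$. Theorem~\ref{th:calculus} and the continuity of $\cE_\eps$ therefore give
\begin{equation}\label{increment}
 F(1)-F(0)=\bigl(\cE_\eps(\psi)+o(1)\bigr)L^n,
\end{equation}
uniformly in $q$.

(i) We have $P_1^{-1}=L^2G_q^{L\psi_L}$ and $P_0^{-1}=L^2G_q$. For large $L$ it follows from \eqref{sandwich} and \eqref{det2} that $\cF(G_q^{L\psi_L})\le F(1)$ and
\[
 \log|d_L(q)|+F(0)\le C\eps^{n/2}L^n+CL^{n/4}.
\]
Now use \eqref{increment}, let $\eps\to0$ and apply Lemma~\ref{le:symbol}.

(ii) Let $q=1$ and $\eps_0:=L^{-2}e^{-L^{1/3}}$. By Lemma~\ref{le:count}\,(ii),
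\[
 \cF(2\eps P_1^{-1})-\cF(\eps_0P_1^{-1})=\int_{\eps_0}^{2\eps}\cN_1(s)\frac{\mathrm ds}s
 \le C\eps L^n+CL^{n-\frac12+\frac13}.
\]
Since $\cF(2\eps P_1^{-1})\ge F(1)-F(0)$, the assertion follows from \eqref{increment} and Lemma~\ref{le:symbol}.
\end{proof}

\section{A Krein-type formula and extremal potentials}\label{sec:krein}

In this section we construct, for each large integer $L$, a small perturbation of the potential $q=1$ for which $\Phi_L$ is asymptotically maximal. We first prove a general lemma on matrices. Then we apply it to a discretization of $G_1$.

For a matrix $M$ let $M_{IJ}$ be the submatrix with rows $I$ and columns $J$. The empty minor equals $1$. Put $\fm(M):=\max_Z|\det M_{ZZ}|$ and
\begin{equation}\label{CB}
 \cD(M):=\tfrac12\log\det(I+M^*M)=\tfrac12\log\sum_{|I|=|J|}|\det M_{IJ}|^2.
\end{equation}
Clearly, $\cD(M)\ge\cF(M)$. As before, $M^\theta$ has the entries $e^{\theta_i-\theta_j}M_{ij}$.

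\begin{lem}\label{le:matrix}
For every complex $m\times m$ matrix $M$ with $m\ge2$ there is a $\theta\in\dR^m$ such that
\[
 \cD\bigl(m^{-3-6\log_2m}M^\theta\bigr)\le\log\fm(M)+1.
\]
\end{lem}

\begin{proof}
Let $a:=3\log_2m$ and $\gamma:=m^a$.

\emph{Step 1: if an $m\times m$ matrix $N$ satisfies $\fm(N)\le1$, then for some $\theta$ all entries of $N^\theta$ have modulus at most $\gamma$.}
The weight of a collection of arcs $i\to j$ is the product of the corresponding $|N_{ij}|$. We claim that every simple cycle of length $k$ has weight at most $k^{ak}$. This is clear for $k=1$. Suppose that $\Gamma$ is a shortest counterexample, of length $k\ge2$ and weight $w$.

Let $\pi\ne\Gamma$ be a permutation of the vertices of $\Gamma$. Complete each arc $i\to\pi(i)$ to a simple cycle $\Gamma_i$ by following $\Gamma$ from $\pi(i)$ to $i$. If the arc belongs to $\Gamma$, then $\Gamma_i=\Gamma$. For the other arcs, of which there are $r\ge2$, the length $l_i$ of $\Gamma_i$ satisfies $1\le l_i<k$. Taken together, the added paths enter each vertex as often as they leave it. So they cover each arc of $\Gamma$ the same number of times, say $s$. Let a prime indicate a sum or product over the $r$ arcs outside $\Gamma$. Comparing lengths and weights we get
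\[
 {\sum}'l_i=k\nu,\qquad
 \operatorname{weight}(\pi)=w^{1-\nu}{\prod}'\operatorname{weight}(\Gamma_i),\qquad \nu:=1+s+r-k.
\]
In particular, $\nu>0$. By the minimality of $k$, and since $(l/k)^l\le\frac12$ for $1\le l<k$,
\[
 \operatorname{weight}(\pi)\le w\,{\prod}'(l_i/k)^{al_i}\le w\,m^{-3r}.
\]
There are at most $m^{2r}$ permutations with a given $r$. Hence the principal minor on the vertices of $\Gamma$ has modulus at least $w(1-\sum_{r\ge2}m^{-r})\ge w/2>1$. This contradiction proves the claim.

Consequently every closed path of length $k$ has weight at most $\gamma^k$. Define $e^{\theta_j}$ as the supremum of $\gamma^{-\rm length}\cdot{\rm weight}$ over all paths ending at $j$, including the empty one. This supremum is finite and at least $1$, and $e^{\theta_i}|N_{ij}|\le\gamma e^{\theta_j}$.

\emph{Step 2.}
Let $\beta:=1/(m\gamma)$. For each $i$ consider the pair consisting of the $i$th row of $\beta M$ and the $i$th row of the identity matrix. Selecting the rows of $\beta M$ with $i\in I$ and the rows of the identity with $i\notin J$ produces the determinant $\pm\det(\beta M)_{IJ}$. Principal minors correspond to selections of one row from each pair.

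Let $Z$ give the largest principal minor of $\beta M$. Denote the selected rows by $b_i$ and their partners by $b_i'$, and write $b_i'=\sum_jN_{ij}b_j$. Then
\[
 |\det(\beta M)_{IJ}|=\beta^{|Z|}|\det M_{ZZ}|\,|\det N_{I'J'}|,
\]
where $I'=(I\setminus Z)\cup(Z\setminus J)$ and $J'=(J\setminus Z)\cup(Z\setminus I)$. The choice of $Z$ implies that $\fm(N)\le1$. Take $\theta$ from Step 1. Since $1_{I'}-1_{J'}=1_I-1_J$, the last formula also holds for $M^\theta$ and $N^\theta$. Moreover, $|\det(N^\theta)_{I'J'}|\le\beta^{-|I'|}$ and $|I'|\le|I|+|Z|$. Hence all minors of $\beta^2M^\theta$ have modulus at most $\fm(M)$. The lemma now follows from \eqref{CB}, applied to $m^{-1}\beta^2M^\theta$, because $\sum_k\binom mk^2m^{-2k}<3$.
\end{proof}

From now on $L$ is a large integer, and
\[
 \delta:=2\pi L^{-2},\qquad X:=\delta\dZ^n/2\pi\dZ^n,\qquad\tau:=e^{-L^{1/4}}.
\]
For $x\in X$ let $B_x$ be the ball with centre $x$ and radius $\delta/3$. Let $\varphi_x$ be the positive radial solution of $(-\Delta+1)\varphi_x=0$ in $B_x$, extended by zero and normalized in $L_2$. It is comparable to $\delta^{-n/2}$ on $B_x$. The matrix
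\[
 g_{xy}:=(G_1\varphi_y,\varphi_x),\qquad x,y\in X,
\]
has norm at most $1$, and its entries depend only on $x-y$.

\begin{lem}\label{le:sample}
If $\psi_L\to\psi$ as in Proposition~\ref{pr:szego}, then
\[
 \cF\bigl(\tau^2g^{L\psi_L}\bigr)\ge\bigl(\cE(\psi)-o(1)\bigr)L^n.
\]
\end{lem}

\begin{proof}
Let $S$ and $S_\pm$ map the $x$th basis vector of $\dC^X$ to $\varphi_x$ and to $e^{\pm L(\psi_L-\psi_L(x))}\varphi_x$, respectively. Then $S$ is an isometry, $\|S_\pm-S\|=O(1/L)$, and
\[
 g^{L\psi_L}=S_-^*GS_+,\qquad G:=G_1^{L\psi_L}.
\]
Split the singular value decomposition as $G=G'+G''$, where $G'$ contains the singular values greater than $1$. A function $u$ in the range of $G'$ satisfies $\|G^{-1}u\|\le\|u\|$. By \eqref{energy} this gives $\|\nabla u\|\le CL\|u\|$. The same bound holds on the range of $G'^*$, because $G^*=G_1^{-L\psi_L}$.

Let $\bar u$ be obtained by averaging $u$ over the cubes of side $\delta$ centred at the points of $X$. Then $\|S^*\bar u\|\ge c\|\bar u\|$. Also $\|u-\bar u\|\le C\|u\|/L$ by Poincar\'e's inequality. Thus, for large $L$, the operators $S_\pm^*$ are bounded below by some $c_1>0$ on both ranges. It follows that
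\[
 s_k\bigl(g^{L\psi_L}\bigr)\ge s_k(S_-^*G'S_+)-4\ge c_1^2s_k(G')-4.
\]
Hence $\tau^2s_k(g^{L\psi_L})\ge e^{-L^{1/3}}s_k(G)$ whenever the right-hand side is at least $1$. It remains to apply Proposition~\ref{pr:szego}\,(ii).
\end{proof}

Let $X_0:=\{x\in X\colon B_x\subset\Omega_0\}$ and $X_1:=\{x\in X\colon B_x\cap\Omega=\emptyset\}$.

\begin{prop}\label{pr:minor}
There are pairwise disjoint sets $I\subset X_0$, $J\subset X_1$ and $Z\subset X$, with $|I|=|J|$, such that
\[
 e^{L|I|}\tau^{|Z|}\,|\det g_{I\cup Z,J\cup Z}|\ge\exp\bigl((\cC/n-o(1))L^n\bigr).
\]
\end{prop}

\begin{proof}
Consider the set of pairs $e=(e_-,e_+)$ which are either diagonal in $X\times X$ or belong to $X_0\times X_1$. Put $\ell_e:=0$ in the first case and $\ell_e:=L$ in the second. Define
\[
 M_{ee'}:=\tau\exp(\ell_e)\,g_{e_-e'_+}.
\]
A non-zero principal minor of $M$ has no repeated row or column of $g$. So it is of the form $\pm e^{L|I|}\tau^{|I|+|Z|}\det g_{I\cup Z,J\cup Z}$ with sets as in the statement. It therefore suffices to show that $\liminf L^{-n}\log\fm(M)\ge\cC/n$. Let
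\[
 f(\phi):=\cD(\tau^2g^\phi),\qquad\phi\in\dR^X.
\]

\emph{Step 1: choice of a weight.}
Take $\theta$ from Lemma~\ref{le:matrix}. The size of $M$ is at most $L^{4n}$, so the scalar factor in that lemma exceeds $\tau$ for large $L$. Put
\[
 a(x):=\max_{e_-=x}(\theta_e+\ell_e),\qquad b(y):=\min_{e_+=y}\theta_e.
\]
Then $\tau e^age^{-b}$ is a submatrix of $M^\theta$. The diagonal pairs show that $a\ge b$. The other pairs show that $a(x)\ge b(y)+L$ for $x\in X_0$ and $y\in X_1$. After adding a constant to $\theta$ we have $a\ge L$ on $X_0$ and $b\le0$ on $X_1$. Let $\phi:=a$ on $X_0$ and $\phi:=b$ elsewhere. Since $b\le\phi\le a$, formula \eqref{CB} yields $f(\phi)\le\log\fm(M)+1$.

\emph{Step 2: truncation.}
We have $2f(\phi)=\log\det N-2\sum_x\phi(x)$, where
\[
 N=e^{2\phi}+\tau^4g^*e^{2\phi}g=\sum_xe^{2\phi(x)}Q_x
\]
with fixed matrices $Q_x\ge0$. For $x\ne y$ the mixed second derivative of $f$ is a negative multiple of $\tr(N^{-1}Q_xN^{-1}Q_y)\ge0$. Hence $f$ is submodular:
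\[
 f(\max(\phi,\phi'))+f(\min(\phi,\phi'))\le f(\phi)+f(\phi').
\]
Moreover, $f\ge0$, and $f\le\tau^4|X|\le1$ on constants. We may therefore truncate $\phi$ at the levels $0$ and $L$ and obtain
\[
 0\le\phi\le L,\quad\phi|_{X_0}=L,\quad\phi|_{X_1}=0,\quad f(\phi)\le\log\fm(M)+3.
\]

\emph{Step 3: smoothing.}
Fix a small $s>0$ and a non-zero function $0\le\rho\in C^\infty(\dT)$ supported sufficiently close to $0$. Put
\[
 \psi_L(x):=\frac{\sum_{y\in X}\rho(x-y)\phi(y)}{L\sum_{y\in X}\rho(y)},\qquad x\in\dT.
\]
On $X$ the function $L\psi_L$ is a convex combination of translates of $\phi$. The function $f$ is translation invariant, and it is convex by \eqref{CB}. Therefore $f(L\psi_L)\le f(\phi)$.

The functions $\psi_L$ are bounded in $C^\infty(\dT)$. So every sequence $L\to\infty$ has a subsequence along which they converge to some $\psi$. This limit belongs to $C_0^\infty(\Theta_s\Omega)$ and equals $1$ on $\Theta_s\Omega_0$. By Lemma~\ref{le:sample},
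\[
 \liminf_{L\to\infty}L^{-n}\log\fm(M)\ge\frac{c_n}n\capa(\Theta_s\Omega_0,\Theta_s\Omega).
\]
Now let $s\to0$ and use \eqref{stable}.
\end{proof}

The next lemma shows that a potential can imitate the rank one operator $E_x:=(\cdot,\varphi_x)\varphi_x$. Let $\pi_x$ be the orthogonal projection of $L_2(\dT)$ onto $\cH_1(B_x)$, the space of $L_2$-solutions of $(-\Delta+1)u=0$ in $B_x$.

\begin{lem}\label{le:bump}
There is a constant $b$ with the following property. For large $L$ there is a real function $w$, supported in $B_0$, such that
\[
 \|w\|_\infty\le L^b,\qquad\|\pi_0w\pi_0-E_0\|\le\epsilon_L:=\exp(-L^{5n}),
\]
and $w$ is uniformly within $\epsilon_L$ of a trigonometric polynomial of degree at most $L^b$.
\end{lem}

\begin{proof}
Let $u,v\in\cH_1(B_0)$ be unit vectors. The spherical mean of $u$ is a multiple of $\varphi_0$, so $(u,\varphi_0)=u(0)/\varphi_0(0)$. The function $u(x)\cos x_{n+1}$ is harmonic, and the same holds for $v$. By the Cauchy estimates for harmonic functions, $u\overline v$ is the sum of its homogeneous Taylor terms $f_j$ for $|x|<r_0:=c\delta$, and
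\[
 |f_j(x)|\le C\delta^{-n}(|x|/r_0)^j,\qquad x\in\dR^n.
\]

Fix a real function $\Psi$ whose Fourier transform is a compactly supported function of Gevrey class $2$, equal to $1$ near the origin. Then $|\Psi(x)|\le Ce^{-c|x|^{1/2}}$, and $\int\Psi f=f(0)$ for every polynomial $f$. Let $d:=L^{5n+1}$, $N:=L^{10n+6}$ and $\Psi_N(x):=N^n\Psi(Nx)$. Since $(Nr_0)^{1/2}\ge cLd$ and $\log(1+y)\le y^{1/2}$, we have
\[
 \int_{|x|>r_0/e}|\Psi_N(x)|\,(1+|x|/r_0)^d\rmd x\le e^{-d}
\]
for large $L$. Splitting the Taylor series at degree $d$ gives
\[
 \Bigl|\int_{|x|\le r_0/e}\Psi_Nu\overline v\rmd x-u(0)\overline{v(0)}\Bigr|\le C\delta^{-n}d\,e^{-d}.
\]
Hence $w:=\varphi_0(0)^{-2}\Psi_N1_{\{|x|\le r_0/e\}}$ has the first two properties. The periodization of $\varphi_0(0)^{-2}\Psi_N$ is a trigonometric polynomial of degree $O(N)$. By the decay of $\Psi$ it differs from $w$ by at most $\epsilon_L$.
\end{proof}

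\begin{prop}\label{pr:extremal}
There are complex trigonometric polynomials $W_L$ of degree at most $L^b$ such that, as $L\to\infty$,
\[
 \|W_L\|_\infty\le e^{-L^{1/5}},\qquad\Phi_L(1+W_L)\ge\bigl(\cC/n-o(1)\bigr)L^n.
\]
\end{prop}

\begin{proof}
Take $I$, $J$, $Z$ from Proposition~\ref{pr:minor}, and put $m:=|X|=L^{2n}$. For $\zeta\in\dC^Z$ with $|\zeta_z|\le1$, also regarded as a diagonal matrix, consider the perturbations
\[
 W_\zeta:=\tau\sum_{z\in Z}\zeta_zw_z,\qquad
 \widetilde W_\zeta:=\tau\sum_{z\in Z}\zeta_zE_z,\qquad w_z:=w(\cdot-z).
\]
Both have norm at most $\frac12$. Let $\Gamma(\zeta)$ be the $I\times J$ matrix with entries $((A_1+W_\zeta)^{-1}\varphi_y,\varphi_x)$. Define $\widetilde\Gamma(\zeta)$ in the same way with $\widetilde W_\zeta$. Both matrices have norm at most $2$.

For the perturbation of finite rank we have the Krein-type formula
\[
 \widetilde\Gamma(\zeta)=g_{IJ}-\tau g_{IZ}\,\zeta\,(1+\tau g_{ZZ}\zeta)^{-1}g_{ZJ}.
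\]
The function $\Xi(\zeta):=\det(1+\tau g_{ZZ}\zeta)$ is bounded by $(1+\tau)^m\le2$, and
\[
 \Xi(\zeta)\det\widetilde\Gamma(\zeta)=\det\begin{pmatrix}g_{IJ}&\tau g_{IZ}\zeta\\g_{ZJ}&1+\tau g_{ZZ}\zeta\end{pmatrix}.
\]
The coefficient of $\prod_{z\in Z}\zeta_z$ in this polynomial is $\pm\tau^{|Z|}\det g_{I\cup Z,J\cup Z}$.

We compare it with the same Taylor coefficient of $\Xi\det\Gamma$. Only monomials without repeated variables contribute. By the Neumann series, the coefficient of such a monomial in $\Gamma_{xy}$ is a sum of at most $m!$ terms
\[
 (-\tau)^l\,(G_1w_{z_1}G_1\cdots w_{z_l}G_1\varphi_y,\varphi_x),
\]
in which $x,z_1,\dots,z_l,y$ are distinct. For $z\ne z'$ the range of $1_{B_z}G_1 1_{B_{z'}}$ lies in $\cH_1(B_z)$. The same applies to the adjoint, so $1_{B_z}G_11_{B_{z'}}=\pi_zG_1\pi_{z'}$. Thus each $w_z$ in these terms may be replaced by $\pi_zw_z\pi_z$. By Lemma~\ref{le:bump} the corresponding coefficients of $\Gamma_{xy}$ and $\widetilde\Gamma_{xy}$ differ by at most $m\cdot m!\,\epsilon_L$.

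The coefficient of $\prod_z\zeta_z$ in $\Xi\det\Gamma$ is a sum of at most $m!(m+1)^m$ products of at most $m+1$ Taylor coefficients. Each of these is bounded by $2$, by Cauchy's inequality. The same is true for $\Xi\det\widetilde\Gamma$. So for large $L$ the two coefficients of $\prod_z\zeta_z$ differ by at most $e^{m^2}\epsilon_L$. By Cauchy's inequality again, there is a $\zeta$ with
\[
 2|\det\Gamma(\zeta)|\ge\tau^{|Z|}|\det g_{I\cup Z,J\cup Z}|-e^{m^2}\epsilon_L.
\]

Let $W_L$ be obtained from $W_\zeta$ by replacing $w$ with the trigonometric polynomial of Lemma~\ref{le:bump}. It has the required degree and norm. The determinant of the resulting matrix $\Gamma_L$ differs from $\det\Gamma(\zeta)$ by at most $e^{m^2}\epsilon_L$. Since $\Gamma_L$ is a compression of $1_{\Omega_0}G_{1+W_L}1_{\dT\setminus\Omega}$, we have
\[
 \Phi_L(1+W_L)\ge\log\bigl(e^{L|I|}|\det\Gamma_L|\bigr).
\]
As $e^{L|I|+m^2}\epsilon_L\to0$, the assertion follows from Proposition~\ref{pr:minor}.
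\end{proof}

\section{Asymptotics of the widths}\label{sec:main}

We are now ready to state and prove the main results. The constant $\cC$ is always the one in \eqref{defC}. We begin with the bound that holds for all potentials.

\begin{thm}\label{th:upper}
For every condenser and every real $V\in L_\infty(\Omega)$,
\[
 \limsup_{L\to\infty}L^{-n}\cS_V(L)\le\cC/n.
\]
In particular, $\log s_k(R_V)\le-\bigl(\frac{n-1}n+o(1)\bigr)(k/\cC)^{\frac1{n-1}}$ as $k\to\infty$.
\end{thm}

\begin{proof}
Let $q:=V$ on $\Omega$ and $q:=i$ elsewhere. If $A_qu=0$, then $\Imag(A_qu,u)=0$ shows that $u$ vanishes outside $\Omega$. Hence $u=0$ by unique continuation \cite[Section 17.2]{H85}. Since $A_q$ has index zero, it is invertible. The first assertion now follows from Lemma~\ref{le:factor}, \eqref{det1} and Proposition~\ref{pr:szego}\,(i), on minimizing over $\psi$. For the second, take $L=(k/\cC)^{1/(n-1)}$ in the inequality $k(L+\log s_k(R_V))\le\cS_V(L)$.
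\end{proof}

To pass from the potentials of Section~\ref{sec:krein} to random ones we use an estimate of Cartan type.

\begin{lem}\label{le:cartan}
Let $\rho\ge1$, $R\ge4\rho$ and $\eps>0$. Let $v\ge0$ be superharmonic for $|z-z_0|<R$, with $v(z_0)\le\eps$. Then on each line segment in $\{|z-z_0|\le\rho\}$ we have $v\le34\eps$ outside a set of length at most $C_\rho R^{-15}$.
\end{lem}

\begin{proof}
Assume that $z_0=0$. Let $\mu$ be the restriction of the Riesz measure of $v$ to $|\zeta|\le2\rho$, and let $v_1$ be its Green potential in $|z|<R$. Then $v-v_1$ is non-negative and harmonic for $|z|<2\rho$. By Harnack's inequality it is at most $3\eps$ for $|z|\le\rho$.

We may assume that the mass $m$ of $\mu$ is positive. From $v_1(0)\le\eps$ we get $m\log(R/2\rho)\le\eps$. The Green function is at most $\log(2R/|z-\zeta|)$. By Jensen's inequality, the integral of $\exp(v_1/2m)$ over the segment is therefore at most $C(R\rho)^{1/2}$. So the subset where $v_1>31\eps$ has length at most $C(R\rho)^{1/2}(R/2\rho)^{-31/2}$.
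\end{proof}

Let $\gamma_j$, $j\in\dZ^n$, be independent standard real Gaussian variables, and put
\begin{equation}\label{random}
 W(x):=\sum_{j\in\dZ^n}\sigma_j\gamma_je_j(x),\qquad e_j(x):=\cos(j\cdot x)+\sin(j\cdot x).
\end{equation}
We assume that $\sigma_j>0$ and
\begin{equation}\label{sigma}
 \sum_j\sigma_j<\infty,\qquad\log(1/\sigma_j)=O(|j|^\beta)\quad\text{as }|j|\to\infty,\text{ for every }\beta>0.
\end{equation}
Then $W$ is almost surely continuous. For example, $\sigma_j=\eps\exp(-\log^2(1+|j|))$ is admissible for each $\eps>0$ and gives $W\in C^\infty(\dT)$ almost surely.

\begin{thm}\label{th:main}
Let $V_0\in L_\infty(\dT)$ be real and let $W$ be as in \eqref{random} and \eqref{sigma}. Then almost surely, for almost every $t\in\dR$, the potential $V=t(V_0+W)$ satisfies
\begin{equation}\label{law}
 \lim_{L\to\infty}L^{-n}\cS_V(L)=\frac\cC n,\qquad
 \lim_{k\to\infty}k^{-\frac1{n-1}}\log s_k(R_V)=-\cC^{-\frac1{n-1}}
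\end{equation}
for all condensers simultaneously.
\end{thm}

\begin{proof}
We first fix a condenser and let $L$ run through the integers. For a sequence $\eps_L\to0$ define
\[
 v_L(q):=\cC/n+\eps_L-L^{-n}\bigl(\log|d_L(q)|+\Phi_L(q)\bigr)
\]
if $\|q\|_\infty\le L^{1/2}$ and $A_q$ is invertible. Otherwise put $v_L(q):=\infty$. By Lemma~\ref{le:factor} and Proposition~\ref{pr:szego}\,(i) we can choose $\eps_L$ so that $v_L>0$ everywhere. By Proposition~\ref{pr:extremal} and \eqref{det1} we have $v_L(1+W_L)\to0$.

Let $z\mapsto q_z$ be holomorphic in a disc, with $\|q_z\|_\infty\le L^{1/2}$ and with $v_L(q_z)$ finite at the centre. Then $v_L(q_z)$ is positive and superharmonic outside the isolated zeros of $d_L(q_z)$. It thus extends superharmonically across them, and Lemma~\ref{le:cartan} applies. We use it twice with $R=L^{1/5}$.

First let $q_z:=\Real W_L+z\Imag W_L-z^2$ and $z_0:=i$, so that $q_{z_0}=1+W_L$. The exceptional subset of $[-1,1]$ has length $O(L^{-3})$. Hence there is a real $z$ with $|z|\le1/L$ for which the real trigonometric polynomial $U_L:=q_z$ satisfies $v_L(U_L)\le34v_L(1+W_L)$. Write $U_L=\sum_ju_je_j$. The bounds on the degree and the norm of $W_L$, together with \eqref{sigma}, give
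\begin{equation}\label{CM}
 \|U_L\|_\infty\to0,\qquad
 \|U_L\|_\sigma:=\Bigl(\sum_j|u_j/\sigma_j|^2\Bigr)^{1/2}=O(L^{-2}).
\end{equation}
Put $\eps_L':=34v_L(U_L)$, so that $\eps_L'\to0$.

Next fix $\rho\ge2$. Let $q_z:=U_L+zq$ and $z_0:=0$, where $\|q\|_\infty\le\rho$. For large $L$ we obtain, uniformly in $q$,
\begin{equation}\label{line}
 \bigl|\{t\in[-\rho,\rho]\colon v_L(U_L+tq)>\eps_L'\}\bigr|\le C_\rho L^{-3}.
\end{equation}
For $1/\rho\le|t|\le\rho$ consider the Borel set
\[
 \mathcal B_{L,t}:=\bigl\{f\in C(\dT)\colon\|V_0+f\|_\infty\le\rho-1,\ v_L(t(V_0+f))>\eps_L'\bigr\}.
\]
Shifting a standard Gaussian vector by a vector of length $\ell$ changes the probability of any event by at most $\ell$. Hence
\[
 \mathbb P(W\in\mathcal B_{L,t})\le\mathbb P(W+U_L/t\in\mathcal B_{L,t})+\rho\|U_L\|_\sigma.
\]
For large $L$, the event on the right implies that $q=V_0+W$ satisfies $\|q\|_\infty\le\rho$ and $v_L(U_L+tq)>\eps_L'$. By \eqref{CM}, \eqref{line} and Fubini's theorem,
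\[
 \int_{1/\rho\le|t|\le\rho}\mathbb P(W\in\mathcal B_{L,t})\rmd t=O(L^{-2}).
\]
We apply the Borel--Cantelli lemma and let $\rho\to\infty$. This shows that $v_L(V)\to0$ for almost every pair $(W,t)$. For these pairs $A_V$ is invertible, and \eqref{det1}, Lemma~\ref{le:factor} and the monotonicity of $\cS_V$ give
\begin{equation}\label{liminf}
 \liminf_{L\to\infty}L^{-n}\cS_V(L)\ge\cC/n.
\end{equation}

There is a countable family of condensers with the following property: for any condenser and any small $s>0$, some member $(\Omega_0',\Omega')$ satisfies $\Theta_s\Omega_0\subset\Omega_0'\subset\Omega_0$ and $\Omega\subset\Omega'\subset\Theta_s\Omega$. To construct it, choose one smooth open set between each two finite unions of rational cubes of which one is compactly contained in the other. Outside a single null set, \eqref{liminf} holds for all members of the family. By monotonicity and \eqref{stable} it then holds for all condensers.

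Together with Theorem~\ref{th:upper} this proves the first formula in \eqref{law}. Finally, $\cS_V$ is a primitive of the non-decreasing function
\[
 \cN_V(L):=\#\{k\colon s_k(R_V)>e^{-L}\}.
\]
Hence $\cN_V(L)\sim\cC L^{n-1}$, which is equivalent to the second formula.
\end{proof}

The next theorem shows that the exceptional set in Theorem~\ref{th:main} cannot be removed, even if the coefficient is allowed to depend on $V$. We write $x=(x_1,x')$.

\begin{thm}\label{th:baire}
Let $n\ge3$, $\Omega=\{|x|<2\}$ and $\Omega_0=\{x_1^2+|x'|^2/\eps^2<1\}$, where $\eps>0$ is sufficiently small. Then the following statements hold.
\begin{enumerate}
\item[(i)] Every real trigonometric polynomial $V$, including $V=0$, satisfies $\limsup_{L\to\infty}L^{-n}\cS_V(L)\le\cC/(2n)$.
\item[(ii)] For all $V$ in a dense $G_\delta$ subset of $C^\infty(\dT;\dR)$,
\[
 \liminf_{L\to\infty}L^{-n}\cS_V(L)\le\frac\cC{2n},\qquad
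 \limsup_{L\to\infty}L^{-n}\cS_V(L)=\frac\cC n.
\]
For these $V$ the sequence $k^{-1/(n-1)}\log s_k(R_V)$ has no limit.
\end{enumerate}
\end{thm}

\begin{proof}
(i) Let $\psi$ be admissible in the definition of the capacity, and let $|x_1|<1$. Morrey's inequality in $\dR^{n-1}$ gives $1\le C\int|\nabla\psi(x_1,x')|^n\rmd x'$. Thus $\cC$ is bounded below independently of $\eps$.

Let $u\in\cH_V(\Omega)$ be a unit vector and let $y=(y_1,0)$ with $|y_1|\le1$. The function $u$ is real-analytic. We claim that
\begin{equation}\label{taylor}
 |\partial^\alpha u(y)|\le C_V\,\alpha!\,r_0^{-|\alpha|},
\end{equation}
where $r_0>0$ is small and depends only on $n$. Choose $b$ with $|\partial^\alpha V|\le b^{1+|\alpha|}$ for all $\alpha$. By interior regularity, $|u|\le C_V$ on $B(y,\frac12)$. We use the gradient estimate
\[
 |\nabla f(x)|\le C_0\Bigl(\rho^{-1}\sup_{B(x,\rho)}|f|+\rho\sup_{B(x,\rho)}|\Delta f|\Bigr),\qquad C_0=C_0(n)\ge1,
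\]
with $\rho=1/(2k)$, where $k$ is so large that $\rho^2be^b\le1$. Induction over $j\le k$ shows that $|\partial^\alpha u|\le C_V(2C_0/\rho)^j$ for $|\alpha|=j$ and $|x-y|\le\frac12-j\rho$. Indeed, if this holds up to order $j$, then by Leibniz' rule
\[
 |\Delta\partial^\alpha u|=|\partial^\alpha(Vu)|\le C_Vb\,(2C_0/\rho+b)^j\le C_Vbe^b(2C_0/\rho)^j,
\]
and the gradient estimate gives the bound of order $j+1$. The case $j=k$ yields \eqref{taylor} for $|\alpha|=k$. The finitely many smaller orders are absorbed into $C_V$.

Let $\kappa:=\log(r_0/(e\eps))$, $k:=\lceil4L\rceil$ and $l:=\lceil2L/\kappa\rceil$. Choose points $y$ on the axis with spacing at most $r_0/e$; their number depends only on $n$. At each of them impose the conditions
\[
 \partial^\alpha u(y)=0\qquad\text{for }|\alpha|\le k,\ |\alpha'|\le l,\ \alpha_n\le1.
\]
These are at most $C(n)(k+1)(l+1)^{n-2}$ linear conditions. By the equation $\partial_n^2u=Vu-\sum_{j<n}\partial_j^2u$ and induction over $\alpha_n$, they imply the same conditions without the restriction $\alpha_n\le1$.

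For $x\in\Omega_0$ and the nearest $y$, the Taylor term of index $\alpha$ is at most $C_Ve^{-|\alpha|-\kappa|\alpha'|}$ by \eqref{taylor}. Hence $|u|\le C_V'e^{-2L}$ on $\Omega_0$. The min-max principle gives
\[
 \limsup_{L\to\infty}L^{1-n}\cN_V(L)\le C'(n)\kappa^{2-n}.
\]
For small $\eps$ this is at most $\cC/2$, and (i) follows by integration.

(ii) The space $\cH_V(\Omega)$ is the orthogonal complement of the range of $T_V:=-\Delta+V\colon H_0^2(\Omega)\to L_2(\Omega)$. This operator has closed range and is injective by unique continuation. So the projection $I-T_V(T_V^*T_V)^{-1}T_V^*$ onto $\cH_V(\Omega)$ is norm continuous in $V$. Therefore $\cS_V(L)$ is continuous in $V$, and for each positive integer $j$ the sets
\begin{gather*}
 \bigl\{V\colon L^{-n}\cS_V(L)<\cC/(2n)+1/j\ \text{ for some }L\ge j\bigr\},\\
 \bigl\{V\colon L^{-n}\cS_V(L)>\cC/n-1/j\ \text{ for some }L\ge j\bigr\}
\end{gather*}
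are open in $C^\infty(\dT;\dR)$. The first is dense by (i). The second is dense by Theorem~\ref{th:main}, since $W$ can be taken small in $C^\infty$ and $t$ close to $1$. Baire's theorem and Theorem~\ref{th:upper} now give the two relations. If $k^{-1/(n-1)}\log s_k(R_V)$ had a limit in $[-\infty,0]$, then $L^{-n}\cS_V(L)$ would have a limit in $[0,\infty]$.
\end{proof}

Finally we apply the results to a $\delta$-interaction on $\Sigma:=\partial\Omega_0$ which is observed only from $\partial\Omega$. Let $\alpha\in C(\Sigma)$ be strictly positive or strictly negative. Denote by $\Lambda_0$ and $\Lambda_\alpha$ the Dirichlet-to-Neumann maps on $\partial\Omega$ for $-\Delta+V$ and $-\Delta+V-\alpha\delta_\Sigma$. We assume that $0$ is not a Dirichlet eigenvalue of either operator in $\Omega$, nor of $-\Delta+V$ in $\Omega_0$.

\begin{cor}\label{co:dtn}
If $V$ satisfies the conclusion of Theorem~\ref{th:main}, then in $L_2(\partial\Omega)$
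\[
 \log s_k(\Lambda_0-\Lambda_\alpha)\sim-2\,(k/\cC)^{\frac1{n-1}},\qquad k\to\infty.
\]
\end{cor}

\begin{proof}
Let $A$ be the Dirichlet realization of $-\Delta+V$ in $\Omega$, and let $\gamma$ be the trace on $\Sigma$. The Poisson operator $K\colon L_2(\partial\Omega)\to\cH_V(\Omega)$ is bounded, being the adjoint of $-\partial_\nu A^{-1}$. The same holds for the Poisson operator in $\Omega_0$. Put $T:=\gamma K$ and $M:=\gamma A^{-1}\gamma^*$.

The perturbed solution with boundary value $f$ satisfies $u=Kf+A^{-1}\gamma^*\alpha\gamma u$. Green's identity therefore gives the Krein-type formula
\[
 \Lambda_0-\Lambda_\alpha=T^*(\alpha^{-1}-M)^{-1}T.
\]
Since $M$ is compact and self-adjoint in $L_2(\Sigma)$, the middle factor differs from a strictly definite operator by an operator of finite rank. So, up to constant factors and a bounded shift of the index, $s_k(\Lambda_0-\Lambda_\alpha)$ equals $s_k(T)^2$.

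Let $R^{(s)}$ be the restriction operator of the condenser $(\Theta_s\Omega_0,\Theta_s\Omega)$. By interior regularity and the boundedness of the two Poisson operators, for small $s>0$ the operator $R^{(s)}$ factorizes through $T$, and $T$ factorizes through $R^{(-s)}$. Thus $c\,s_k(R^{(s)})\le s_k(T)\le Cs_k(R^{(-s)})$. It remains to apply \eqref{law} and \eqref{stable}.
\end{proof}

\begin{ex}
For concentric balls of radii $r_0<r_1$ the capacity equals $n\omega_n(\log(r_1/r_0))^{1-n}$. Hence
\[
 \cC=\frac2{(n-1)!}\Bigl(\log\frac{r_1}{r_0}\Bigr)^{1-n}.
\]
For $V=0$ the singular values are $(r_0/r_1)^{l+n/2}$, with the multiplicities of the spherical harmonics of degree $l$. So in this geometry the Laplacian itself obeys \eqref{law}.
\end{ex}

\begin{remark}
Theorem~\ref{th:baire}\,(i) shows that for $n\ge3$ the widths of harmonic functions are not in general governed by the conformal capacity. We do not decide whether $k^{-1/(n-1)}\log s_k(R_V)$ converges for $V=0$ and every condenser. Nor do we know whether one may always take $t=1$ in Theorem~\ref{th:main}.
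\end{remark}

\end{document}
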